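\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\dd}{\partial}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title{Periods of smooth maps of the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A map of the two-sphere to itself has a degree, and its periodic orbits
have minimal periods. Which periods are forced by the degree?
For rational maps the question was answered by Baker in 1964 \cite{Ba}:
all of them, with four exceptions in degrees 2, 3 and 4.
For continuous maps no period greater than one is forced.
Maps of class $C^1$ have been studied since the work of Shub and Sullivan
(see \cite{SS}, \cite{Fr}, \cite{LPR}, \cite{Ll}, \cite{My}).
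In degree $|d|\ge 2$ they are now known to have exponentially many periodic
points, and the transversal ones have all odd periods.
However, as far as we know, no even period has been shown to be forced,
even for transversal maps.
We answer the question for all periods that are powers of two,
apart from five pairs (degree, period).

The main theorem implies that a $C^1$ map of degree $d\ge 5$ or $d\le -7$
has an orbit of period 2 (a map of degree 4 need not), and that a $C^1$ map
with $|d|\ge 2$ has orbits of all the periods $8,16,32,\dots$.
No transversality or finiteness is assumed.
The proof uses the Thom conjecture \cite{KM} and its refinement by
Heegaard Floer correction terms, applied in the symmetric square of the sphere.
\end{abstract}
\maketitle

\section{Statement of the theorem}

Let $f:S^2\to S^2$ be a map of class $C^1$ and of degree $d$.
The {\em period} of a point always means its minimal period.
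A {\em 2-cycle} is an unordered pair of distinct points exchanged by $f$.
We denote by $N(f)$ the number of 2-cycles, counted without multiplicities.
It may be infinite.

A fixed point $x$ of a map $g$ is {\em nondegenerate} if
$\det(I-Dg(x))\neq 0$. The sign of this determinant is then the {\em index}
of $x$. The index of a 2-cycle is the index of either of its points as a
fixed point of $f^2$. The map $f$ is {\em transversal} if all fixed points
of all its iterates are nondegenerate.

By the Lefschetz formula the fixed points of $f^2$ have total index $1+d^2$.
This does not produce a 2-cycle, for two reasons.
A fixed point of $f$ with eigenvalue $-1$ can have arbitrarily large index
for $f^2$.
Moreover, even if $f$ is transversal, a fixed point with exactly one
eigenvalue below $-1$ has opposite indices for $f$ and $f^2$, and the degree
does not bound the number of such points.
Accordingly, what is known about a transversal map with $|d|\ge2$ and an even
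number $n$ is that $n$ {\em or} $n/2$ is a period
(see \cite{Fr}, \cite{LPR}, \cite{Ll}).

Put $D=|d+1|$ and suppose that $D\ge 3$.

\begin{thm}\label{main}
Every $C^1$ map $f:S^2\to S^2$ of degree $d$ satisfies
\begin{equation}\label{general}
N(f)\ge\left\lfloor\frac{(D-3)^2}{4}\right\rfloor-1 .
\end{equation}
If all fixed points of $f^2$ are nondegenerate, then $f$ has at least
\begin{equation}\label{generic}
\frac{(D-1)(D-2)}{2}
\end{equation}
2-cycles of index $+1$.
\end{thm}

The right-hand side of \eqref{general} is positive as soon as $D\ge 6$.
The fixed point set of $f$ is arbitrary; it may contain curves or Cantor sets.

\begin{rmk}
Some smoothness is necessary. For $d\ne0$ the continuous map
$re^{i\theta}\mapsto 2re^{id\theta}$ has degree $d$, and its only periodic
points are the two poles \cite{SS}.
It is enough, however, that $f$ be continuous everywhere and $C^1$ near the
fixed point set of $f^2$. Indeed, such a map can be uniformly approximated by
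$C^1$ maps which agree with it on a fixed neighborhood of that set, and a close
enough approximation has the same 2-cycles.
\end{rmk}

\begin{rmk}
The closest earlier work is Myszkowski's proof of Shub's growth rate
conjecture on $S^2$ \cite{My}. He intersects two graphs in $S^2\times S^2$ and
uses signatures of links to bound the number of fixed points of $f^n$ from below.
His count includes the points of lower period. Thus it says nothing about
2-cycles if $f$ has many fixed points, and nothing about periods at all if $f$
has infinitely many.
We use his description of the link at an isolated intersection of two surfaces.

We make the fixed points disappear from the count by passing to the symmetric
square of $S^2$. Lundberg, Rosen and Zhang \cite{LRZ} applied the Thom
conjecture in this space to count zeros of polynomials in $z$ and $\bar z$.
For antiholomorphic $f$ the proof of \eqref{generic} below reduces to theirs.
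The obstruction behind Lemma \ref{floer} is that of Borodzik and Livingston
\cite{BL} (cf.\ also \cite{AG}).
\end{rmk}

\section{Proof of Theorem 1}

Identify $S^2$ with $\CP^1$. Let $X=S^2\times S^2$ and $\iota(x,y)=(y,x)$.
Sending $(x,y)$ to the binary quadratic form with roots $x$ and $y$ gives a
holomorphic map
$$\pi:X\to\CP^2$$
whose fibers are the orbits of $\iota$. On $\C\times\C$ we use the coordinates
$$s=\frac{x+y}{2},\qquad w=\frac{x-y}{2}.$$
Then $\iota(s,w)=(s,-w)$, and $\pi(s,w)=(s,w^2)$ in suitable holomorphic
coordinates on the affine part of $\CP^2$.
The differential of $\pi$ is invertible off the diagonal. On the diagonal its
kernel is $\{ds=0\}$.

Let $\Gamma=\{(x,f(x))\}\subset X$ be the graph of $f$. We identify a fixed
point $p$ with $(p,p)\in\Gamma$. The map $\pi|_\Gamma$ has three properties.
\begin{itemize}
\item It represents the class $(d+1)[\CP^1]$, because each factor of $X$ is
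mapped isomorphically onto a line.
\item Two distinct points have the same image if and only if they are
$(x,y)$ and $(y,x)$ for a 2-cycle $\{x,y\}$.
\item It is an immersion except on the compact set $P$ of fixed points $p$
at which $Df(p)$ has the eigenvalue $-1$.
\end{itemize}

We start with the case when all fixed points of $f^2$ are nondegenerate.
Then $P$ is empty and $N(f)$ is finite.
At a 2-cycle $\{x,y\}$ the intersection sign of $\Gamma$ and $\iota(\Gamma)$ is
the sign of
$$\det\begin{pmatrix} I& Df(y)\\ Df(x)& I\end{pmatrix}=\det(I-Df^2(x))\ne 0.$$
Since $\pi$ is biholomorphic near $(x,y)$, the sphere $\pi(\Gamma)$ is immersed,
its double points are transverse, and their signs are the indices of the
2-cycles. A $C^1$-small perturbation makes it smooth without changing the double
points or their signs. Reversing its orientation if necessary, which does not
change these signs either, we may assume that its degree is $D$.

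Now we apply the immersed form of the Thom conjecture
(\cite{FS}; see also inequality (1) of \cite{Mi}).
It states that a generically immersed sphere of degree $D\geq1$ in $\CP^2$ has at
least $(D-1)(D-2)/2$ positive double points, whatever the number of negative
ones. This proves \eqref{generic}.

We turn to an arbitrary $C^1$ map. We may assume that $N(f)$ is finite, and we
choose the coordinate on $S^2$ so that $\infty\notin P$.
Let $R\subset P$ be the compact set of fixed points with eigenvalues $1$ and $-1$.
A point of $P\setminus R$ is a nondegenerate, hence isolated, fixed point of $f$.
Therefore every neighborhood of $R$ contains all but finitely many points of $P$.
The set $R$ itself may be complicated, but it can be removed.

\begin{lem}\label{remove}
There is a $C^1$ embedded sphere $\Gamma'\subset X$, homologous to $\Gamma$,
such that $\pi|_{\Gamma'}$ is an injective immersion except at the points coming
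from 2-cycles and at finitely many points of $P\setminus R$.
Near all these exceptional points $\Gamma'$ coincides with $\Gamma$.
\end{lem}

\begin{proof}
If $R$ is empty take $\Gamma'=\Gamma$. Otherwise we first construct coordinates
near $R$.
For $p\in R$ let $E_\pm(p)\subset\C$ be the real eigenlines of $Df(p)$ with
eigenvalues $\pm1$.
For $z$ near $R$ the matrix $Df(z)$ has a simple eigenvalue close to $-1$, so
$E_-$ extends to a continuous line field near $R$.
Approximate it by a smooth line field $\ell$ such that, for $p\in R$, the line
$\ell(p)$ is neither equal to $E_+(p)$ nor orthogonal to $E_-(p)$.

Let $\Lambda$ be the set of points $z$ near $R$ for which $z-f(z)$ is orthogonal
to $\ell(z)$. It contains $R$. Locally it is given by the equation
$\langle z-f(z),e(z)\rangle=0$, where $e$ is a smooth unit vector field spanning
$\ell$. At $p\in R$ the differential of the left-hand side is
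$v\mapsto\langle v-Df(p)v,e(p)\rangle$, which vanishes on $E_+(p)$ and not on
$E_-(p)$. Hence, in a small enough neighborhood of $R$, the set $\Lambda$ is a
one-dimensional $C^1$ submanifold which is transverse to $\ell$ and tangent to
$E_+$ along $R$. An orientation of $\Lambda$ singles out a $C^1$ field of unit
vectors $e(\xi)\in\ell(\xi)$, $\xi\in\Lambda$.

Consider the $C^1$ map $\Lambda\times\R^3\to X$ given by
$$s=\xi+\zeta\, e(\xi),\qquad w=(\eta+i\theta)\,e(\xi).$$
It is injective on the compact set $R\times\{0\}$ and has invertible differential
there. So $(\xi,\zeta,\eta,\theta)$ are coordinates on a neighborhood of $R$ in
$X$. The involution $\iota$ changes the signs of $\eta$ and $\theta$.

At $p\in R$ the tangent plane of $\Gamma$ is $E_+(p)\times E_-(p)$ in the
coordinates $(s,w)$. Thus the projection $(\xi,\eta):\Gamma\to\Lambda\times\R$ is
a local diffeomorphism at the points of $R$, and it is injective on $R$.
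Consequently there are an open neighborhood $J$ of $R$ in $\Lambda$ and numbers
$\rho,\delta>0$ with the following property. Put $U=J\times(-\rho,\rho)$.
In the $\iota$-invariant open set
$$\Omega=\{(\xi,\eta)\in U,\ |\zeta|<\delta,\ |\theta|<\delta\}$$
the sphere $\Gamma$ is the graph
$$\zeta=Z(\xi,\eta),\qquad \theta=\Theta(\xi,\eta)$$
of two $C^1$ functions on $U$.
We take $\Omega$ so small that it contains no point coming from a 2-cycle.

To any such graph we associate the map $v=(a,b):U\to\R^2$, where
$$a=\frac{Z(\xi,\eta)-Z(\xi,-\eta)}{2\eta},\qquad
b=\frac{\Theta(\xi,\eta)+\Theta(\xi,-\eta)}{2},$$
and $a(\xi,0)=\dd_\eta Z(\xi,0)$.
This map is continuous, even in $\eta$, and $C^1$ where $\eta\ne0$.
Its zeros with $\eta\neq0$ correspond to the pairs of distinct points of the
graph exchanged by $\iota$.
Its zeros with $\eta=0$ correspond to the points where the graph meets the
diagonal and has a nonzero tangent vector with $d\xi=d\zeta=0$.
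Hence $\pi$ is an injective immersion on the graph if and only if $v$ has no zeros.

For the graph $\Gamma\cap\Omega$ the zero set $A$ of $v$ lies in $\{\eta=0\}$ and
corresponds to $P\cap\Omega$. It is compact, since $P\cap\Omega$ is obtained from
$P$ by deleting finitely many isolated points.
Choose a $C^1$ function $\chi:U\to[0,1]$ which is even in $\eta$, has compact
support and equals 1 near $A$. For small $\epsilon>0$ the map
$$v_\epsilon(\xi,\eta)=(a_\epsilon,b_\epsilon)=
v\bigl(\xi,\sqrt{\eta^2+\epsilon^2}\bigr)$$
is defined near the support of $\chi$. It is $C^1$, even in $\eta$ and nowhere
zero, and it tends uniformly to $v$ on this support as $\epsilon\to0$. Put
$$Z'=Z+\chi\,\eta\,(a_\epsilon-a),\qquad
\Theta'=\Theta+\chi\,(b_\epsilon-b).$$
These functions are $C^1$, because $\eta a$ and $b$ are. For small $\epsilon$
their graph lies in $\Omega$, and the map associated to it is
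$v'=v+\chi(v_\epsilon-v)$.

Where $\chi=1$ we have $v'=v_\epsilon\neq0$, and where $\chi=0$ we have
$v'=v\ne0$. The closure of $\{0<\chi<1\}$ is compact and disjoint from $A$,
so $v'\ne0$ there too if $\epsilon$ is small.
Replace $\Gamma\cap\Omega$ by the new graph. Since $\Omega$ is $\iota$-invariant,
$\pi$ does not identify a point of $\Omega$ with a point outside it.
The resulting sphere $\Gamma'$ has the required properties.
\end{proof}

Let $B\subset\CP^2$ be a smooth closed 4-ball and let $K$ be a knot in $\dd B$,
which is oriented as the boundary of $B$. A {\em cap} of $K$ is a smooth compact
connected oriented surface properly embedded in $\CP^2\setminus\operatorname{int}B$
with boundary $K$. Its {\em degree} is the absolute value of its class in
$H_2(\CP^2,B)=\Z$. For an alternating knot $K$ we put $\tau(K)=-\sigma(K)/2$,
where $\sigma$ is the signature, normalized so that $\tau=1$ for the right-handed
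trefoil.

\begin{lem}\label{knots}
There are an integer $c$ with $0\le c\le N(f)$ and alternating knots $K_+$, $K_-$,
each having a cap of degree $D$ and genus $c$, such that
$$\tau(K_+)=\tau(K_-)+c.$$
\end{lem}

\begin{proof}
We enclose the finitely many singular points of $\pi(\Gamma')$ in small disjoint
bidisks and find their links.

Let $p\in P\setminus R$ be one of the exceptional points.
Since $I-Df(p)$ is invertible, $\Gamma$ is a graph $s=h(w)$ near $p$.
There are no 2-cycles near $p$, so $h(w)\neq h(-w)$ for small $w\neq 0$.
Put $t=w^2$ and take a bidisk $\{|s-p|\le r',\ |t|\le r\}$, with $r'$ small and
$r$ much smaller. Then $\pi(\Gamma')$ meets its boundary transversely, in the
closed two-strand braid $s=h(\pm\sqrt t)$, $|t|=r$.
This curve is connected, so it is a torus knot $T(2,k)$ with $k$ odd,
of either sign. In particular it is alternating.

At a double point, $\pi(\Gamma')$ consists of two $C^1$ embedded disks with one
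common point. As in \cite[Lemma 3.1]{My}, choose real linear coordinates in a
chart so that both tangent planes project isomorphically to the first factor of
$\R^2\times\R^2$. In a suitable bidisk both disks are graphs over that factor,
and their boundary is the closure of a pure two-strand braid.
As an unoriented link it is $T(2,2m)$ for some $m\in\Z$.
If $m=0$ the link is trivial, and we replace the two disks by disjoint ones.
Let $c$ be the number of double points with $m\ne0$.

At each of these $c$ points the link can be turned into an alternating knot by one
oriented band move in two ways, for which the values of $\tau$ differ by 1.
If the two strands are oriented in the same direction, add a positive or a
negative half-twist. The results are $T(2,2m+1)$ and $T(2,2m-1)$, and
$\tau(T(2,k))=(k-\operatorname{sign}k)/2$ for odd $k$.
If the strands are oriented in opposite directions, the link bounds an unknotted
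annulus with $\pm m$ full twists. Plumb a Hopf band of either sign
$\varepsilon=\pm1$ to this annulus. The result is a twist knot, hence alternating,
with Seifert matrix
$\left(\begin{smallmatrix}\pm m&1\\0&\varepsilon\end{smallmatrix}\right)$.
Its signature is $0$ for one value of $\varepsilon$ and $\pm2$ for the other.

Outside the bidisks $\pi(\Gamma')$ is a compact $C^1$ embedded surface.
Approximate it by a smooth one and round the corners of the bidisks.
Perform one of the two band moves in a collar inside each of the $c$ balls.
Each move joins two boundary circles of a connected surface and so raises the genus
by 1. We get a connected surface of genus $c$ in the complement of finitely many
balls, bounded by one alternating knot on each of them.
(If there are no balls, remove a small one centered on the surface.)

Finally, join the balls into a single ball by tubular neighborhoods of disjoint
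arcs lying in the surface. The genus remains $c$, the degree is $D$, and the
boundary becomes the connected sum of the local knots, which is alternating.
Let $K_+$ be the knot obtained when all $c$ band moves are chosen with the larger
value of $\tau$, and $K_-$ the knot obtained when they are all chosen with the
smaller one. The additivity of the signature gives the stated equality.
\end{proof}

It remains to see which alternating knots have caps.
Heegaard Floer theory associates to a knot $K$ non-negative integers $V_i(K)$,
$i\ge 0$. We use the following known properties.
\begin{enumerate}
\item[(a)] Let $n>0$ and $0\le i\le n/2$. Consider a $\mathrm{Spin}^c$ structure
on the trace of the $n$-surgery on $K$ whose first Chern class takes the value
$\pm(n-2i)$ on a generator of $H_2$. The correction term of its restriction to the
boundary is
$$\frac{(n-2i)^2}{4n}-\frac14-2V_i(K)$$
(see \cite{NW}). This number is zero if the restriction extends over a rational
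homology ball \cite{OS1}.
\item[(b)] If $K$ and $K'$ are joined by a smooth connected oriented cobordism of
genus $c$ in $S^3\times[0,1]$, then $V_{i+c}(K)\le V_i(K')$ for all $i\geq 0$.
This follows from the concordance invariance of $V_i$, the inequality
$V_{i+j}(K_1\#K_2)\le V_i(K_1)+V_j(K_2)$ of \cite{BCG}, and the vanishing of $V_j$
when $j$ is at least the slice genus (see \cite{HW}).
\item[(c)] If $K$ is alternating, then
$V_i(K)=\max\{0,\lceil(\tau(K)-i)/2\rceil\}$ (see \cite{OS2}, \cite{HW}).
\end{enumerate}

\begin{lem}\label{floer}
Let $K$ be an alternating knot with a cap of degree $k\ge1$ and genus $c$. Then
\begin{equation}\label{upper}
\tau(K)\le\lfloor k^2/4\rfloor+c .
\end{equation}
If moreover $c\le k(k-3)/2$, then
\begin{equation}\label{lower}
\tau(K)\ge\frac{(k-1)(k-2)}{2}-c .
\end{equation}
\end{lem}

\begin{proof}
We first move the genus into a collar. After an isotopy, $B$ is a standard ball
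disjoint from a line which is transverse to the cap. The cap meets a thin tubular
neighborhood of this line in normal disks. The complement of this neighborhood and
of $B$ is $S^3\times[0,1]$, with $\dd B=S^3\times\{1\}$.

Put the part of the cap lying in $S^3\times[0,1]$ in normal form \cite{KSS}:
first the minima, then disjoint bands, which may be attached in any order, and then
the maxima. As the cap is connected, some of the bands join the normal disks and the
disks around the minima into a single disk. Attach these bands first.
The level just after them is a knot $K'$ which has a cap of degree $k$ and genus 0.
The rest of the surface is a connected cobordism of genus $c$ from $K'$ to $K$.

The ball on whose boundary $K'$ lies, together with a neighborhood of the capping
disk, is the trace of the $k^2$-surgery on $K'$. The complement of this trace in
$\CP^2$ is a rational homology ball. For an integer $j$ with $0\le j\le(k-1)/2$ put
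$$i_j=\frac{k(k-1-2j)}{2}.$$
The $\mathrm{Spin}^c$ structure on $\CP^2$ whose first Chern class is $2j+1$ times
the generator takes the value $\pm(2j+1)k=\pm(k^2-2i_j)$ on the trace. By (a),
$$V_{i_j}(K')=\frac{(2j+1)^2-1}{8}=\frac{j(j+1)}{2}.$$

Take $j=\lfloor(k-1)/2\rfloor$. By (c) and (b),
$$\frac{\tau(K)-i_j-c}{2}\le V_{i_j+c}(K)\le V_{i_j}(K')=\frac{j(j+1)}{2}.$$
Here $i_j=0$ for odd $k$ and $i_j=k/2$ for even $k$. In both cases
$i_j+j(j+1)=\lfloor k^2/4\rfloor$, which gives \eqref{upper}.

If $c\le k(k-3)/2$ then $k\ge3$, and we may take $j=1$. Since
$i_1=k(k-3)/2\ge c$, property (b) gives
$$1=V_{i_1}(K')\le V_{i_1-c}(K).$$
By (c) we have $\tau(K)\ge i_1-c+1$, which is \eqref{lower}.
\end{proof}

Now let $c$ and $K_\pm$ be as in Lemma \ref{knots}. If $c>D(D-3)/2$, then
$N(f)\ge(D-1)(D-2)/2$, which is stronger than \eqref{general}.
Otherwise we apply \eqref{lower} to $K_-$ and \eqref{upper} to $K_+$:
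$$\frac{(D-1)(D-2)}{2}\le\tau(K_-)+c=\tau(K_+)\le
\left\lfloor\frac{D^2}{4}\right\rfloor+c .$$
Therefore
$$N(f)\ge c\ge\frac{(D-1)(D-2)}{2}-\left\lfloor\frac{D^2}{4}\right\rfloor
=\left\lfloor\frac{(D-3)^2}{4}\right\rfloor-1,$$
and Theorem \ref{main} is proved.

\section{Applications}

If $n\geq 2$ is a power of two, the points of period $n$ of $f$ are exactly the
points of the 2-cycles of $f^{n/2}$.

\begin{prop}\label{dyadic}
Let $n$ be a power of two. A $C^1$ map $f:S^2\to S^2$ of degree $d$ has an orbit of
period $n$ in each of the following cases:
\begin{itemize}
\item $n=2$, and $d\ge5$ or $d\le-7$;
\item $n=4$ and $|d|\ge3$;
\item $n\ge8$ and $|d|\ge2$.
\end{itemize}
In these cases it has at least $\frac12|d|^n-O(|d|^{n/2})$ distinct points of period
$n$, where the implied constant is absolute.
\end{prop}

\begin{rmk}
The list is sharp, except possibly for the five pairs
$$(d,n)=(-4,2),\ (-5,2),\ (-6,2),\ (2,4),\ (-2,4),$$
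which we leave undecided.
For $|d|\le1$ the maps $0$, $2z$ and $2\bar z$ have no period other than 1.
For $d=2,3,4,-2,-3$ the maps
$$z^2-z,\qquad \frac{z^3+2}{3z^2},\qquad z\,\frac{2z^3+1}{4z^3-1},\qquad
\bar z^2,\qquad \frac{3\bar z^2}{2\bar z^3+1}$$
have no 2-cycles. The first three are instances of Baker's exceptions \cite{Ba}.

To check this, note that in each case $f^2$ is rational and has $d^2+1$ fixed
points, counted with multiplicities. The fixed points of $f$ use up this number.
For a rational $f$, a fixed point with multiplier $-1$ has odd multiplicity at least
3 for $f^2$. The first map has one such point and two other fixed points.
The second and the third have multiplier $-1$ at the three cube roots of unity and
fix $\infty$. The third also has multiplier $-1$ at 0, where by the threefold
symmetry the multiplicity is congruent to 1 modulo 3, hence at least 7.
The fourth map has 5 fixed points. The fifth has 10: the origin and the products of
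the three real roots of $2x^3-3x+1$ with the cube roots of unity.
\end{rmk}

\begin{proof}
The degree of $f^{n/2}$ is $d^{n/2}$, and $|d^{n/2}+1|\ge6$ in all the listed cases.
Apply \eqref{general} to $f^{n/2}$.
\end{proof}

\begin{cor}
Every $C^1$ map of $S^2$ with $|d|\ge2$ has infinitely many periods.
\end{cor}

\begin{cor}
Let $|d|\ge2$ and $j\ge1$. If $f$ has only finitely many points of period $2^j$, then
$2^jp$ is a period of $f$ for all sufficiently large primes $p$.
\end{cor}

\begin{proof}
For an odd prime $p$, a point of a 2-cycle of $f^{2^{j-1}p}$ has period $2^j$ or
$2^jp$. By \eqref{general} the number of such points tends to infinity with $p$.
\end{proof}

For nondegenerate maps we find the exact minimum of the number of orbits.

\begin{prop}\label{transversal}
Let $n\geq2$ be a power of two and let $|d|\ge2$. Suppose that all fixed points of
$f^n$ are nondegenerate. Then the number of orbits of period $n$ is at least
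$(d^n-d^{n/2})/n$ if $d>0$ or $n\ge4$, and at least $(d+2)(d+3)/2$ if $d<0$ and
$n=2$.
\end{prop}

\begin{rmk}
Both bounds are sharp. The first is attained by $z^d$ and by $\bar z^{|d|}$.
For the second let $f=\bar r$, where $r$ is a generic rational function of degree
$m=-d$. Then $f^2$ has $m^2+1$ fixed points. Hence the bound is equivalent to the
Khavinson--Neumann estimate $5m-5$ for the number of fixed points of $f$
(\cite{KN}, cf.\ \cite{LRZ}), which is attained by Rhie's examples \cite{Rh}.
\end{rmk}

\begin{proof}
Put $e=d^{n/2}$. If $e>0$, then \eqref{generic} gives $e(e-1)/2$ 2-cycles of
$f^{n/2}$, that is, $e(e-1)$ points of period $n$.
If $n=2$ and $d\le-4$, substitute $D=-d-1$ in \eqref{generic}.
For $n=2$ and $d=-2,-3$ the bound is zero.
\end{proof}

Baker also proved that a polynomial of degree at least 2 has all periods, unless it
is conjugate to $z^2-z$, which lacks the period 2 \cite{Ba}.
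For powers of two the analogous statement holds for all $C^1$ maps of the plane that
expand at infinity.

\begin{prop}\label{plane}
Let $f:\C\to\C$ be a $C^1$ map such that $|f(z)|>|z|$ for all large $|z|$.
Suppose that its winding number on large circles is $d\ge2$. Then $f$ has at least
$\lfloor(d-1)^2/4\rfloor$ 2-cycles.
\end{prop}

\begin{proof}
Assume that the number of 2-cycles is finite.
Interpolating between $\log f$ and $\log z^d$ on a large annulus, we may assume that
$f(z)=z^d$ near infinity. This keeps the inequality $|f(z)|>|z|$, so it changes no
periodic orbit. Extend $f$ to $S^2$. Then $\infty\notin P$, and Lemma \ref{knots}
gives $c$ and $K_\pm$ with $D=d+1$.

The constructions of Lemmas \ref{remove} and \ref{knots} can be carried out in a
compact part of the affine chart with coordinates $(u_1,u_2)=(x+y,xy)$.
Outside a compact set the surface is the curve $(z+z^d,z^{d+1})$.
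For large $r$ this curve meets the boundary of the bidisk
$Q=\{|u_1|\le r,\ |u_2|\le r^2\}$ in the torus knot $T(d,d+1)$.
Thus the part of the cap inside $Q$ is a cobordism of genus $c$ from $K_+$ to
$T(d,d+1)$.

The knot $T(d,d+1)$ has a cap of degree $d$ and genus 0. Indeed, $d$ lines through the
center of a ball give $d$ disjoint disks outside the ball, bounded by $T(d,d)$.
The $d-1$ bands which turn $T(d,d)$ into $T(d,d+1)$ join these disks into one.
Hence $K_+$ also has a cap of degree $d$ and genus $c$.

If $c>(d+1)(d-2)/2$, then $c\ge d(d-1)/2$ and we are done.
Otherwise apply \eqref{lower} to $K_-$ with $k=d+1$ and \eqref{upper} to $K_+$ with
$k=d$. We get
$$\frac{d(d-1)}{2}\le\tau(K_-)+c=\tau(K_+)\le
\left\lfloor\frac{d^2}{4}\right\rfloor+c,$$
so $c\ge\lfloor(d-1)^2/4\rfloor$.
\end{proof}

The iterates of such a map satisfy the same hypothesis, with winding numbers
$d^2,d^3,\dots$.

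\begin{cor}
A map as in Proposition \ref{plane} has orbits of all the periods $4,8,16,\dots$.
If $d\ge3$ it also has an orbit of period 2.
\end{cor}

\begin{rmk}
The argument does not give the full analogue of Baker's theorem.
The involution $\iota$ separates the fixed points of $f^{2k}$ from those of $f^k$, but
we know no four-dimensional quotient which does the same for $f^3$ and $f$.
In particular, we do not know whether every $C^1$ map of $S^2$ of large degree has an
orbit of period 3, or whether every transversal one has an orbit of period 6.
We also do not know whether the constant $1/4$ in \eqref{general} is optimal.
\end{rmk}

\begin{thebibliography}{BCG}

\bibitem[AG]{AG} P.~Aceto, M.~Golla,
{\em Dehn surgeries and rational homology balls},
Algebr. Geom. Topol. {\bf 17} (2017), 487--527.

\bibitem[Ba]{Ba} I.~N.~Baker,
{\em Fixpoints of polynomials and rational functions},
J. London Math. Soc. {\bf 39} (1964), 615--622.

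\bibitem[BCG]{BCG} J.~Bodn\'ar, D.~Celoria, M.~Golla,
{\em A note on cobordisms of algebraic knots},
Algebr. Geom. Topol. {\bf 17} (2017), 2543--2564.

\bibitem[BL]{BL} M.~Borodzik, C.~Livingston,
{\em Heegaard Floer homology and rational cuspidal curves},
Forum Math. Sigma {\bf 2} (2014), e28.

\bibitem[FS]{FS} R.~Fintushel, R.~Stern,
{\em Immersed spheres in 4-manifolds and the immersed Thom conjecture},
Turkish J. Math. {\bf 19} (1995), 145--157.

\bibitem[Fr]{Fr} J.~Franks,
{\em Period doubling and the Lefschetz formula},
Trans. Amer. Math. Soc. {\bf 287} (1985), 275--283.

\bibitem[HW]{HW} J.~Hom, Z.~Wu,
{\em Four-ball genus bounds and a refinement of the Ozsv\'ath--Szab\'o tau invariant},
J. Symplectic Geom. {\bf 14} (2016), 305--323.

\bibitem[KSS]{KSS} A.~Kawauchi, T.~Shibuya, S.~Suzuki,
{\em Descriptions on surfaces in four-space, I. Normal forms},
Math. Sem. Notes Kobe Univ. {\bf 10} (1982), 75--125.

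\bibitem[KN]{KN} D.~Khavinson, G.~Neumann,
{\em On the number of zeros of certain rational harmonic functions},
Proc. Amer. Math. Soc. {\bf 134} (2006), 1077--1085.

\bibitem[KM]{KM} P.~Kronheimer, T.~Mrowka,
{\em The genus of embedded surfaces in the projective plane},
Math. Res. Lett. {\bf 1} (1994), 797--808.

\bibitem[Ll]{Ll} J.~Llibre,
{\em Periods of self-maps on $S^2$ via their homology},
Ukrainian Math. J. (2024).

\bibitem[LPR]{LPR} J.~Llibre, J.~Para\~nos, J.~A.~Rodr\'iguez,
{\em Periods for transversal maps on compact manifolds with a given homology},
Houston J. Math. {\bf 24} (1998), no.~3.

\bibitem[LRZ]{LRZ} E.~Lundberg, Z.~Rosen, T.~Zhang,
{\em On the number of zeros of polyanalytic polynomials},
arXiv:2611.13278.

\bibitem[Mi]{Mi} G.~Mikhalkin,
{\em Adjunction inequality for real algebraic curves},
Math. Res. Lett. {\bf 4} (1997), 45--52.

\bibitem[My]{My} A.~Myszkowski,
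{\em A proof of Shub's growth rate conjecture on the two-sphere},
arXiv:2612.31629.

\bibitem[NW]{NW} Y.~Ni, Z.~Wu,
{\em Cosmetic surgeries on knots in $S^3$},
J. Reine Angew. Math. {\bf 706} (2015), 1--17.

\bibitem[OS1]{OS1} P.~Ozsv\'ath, Z.~Szab\'o,
{\em Absolutely graded Floer homologies and intersection forms for four-manifolds
with boundary},
Adv. Math. {\bf 173} (2003), 179--261.

\bibitem[OS2]{OS2} P.~Ozsv\'ath, Z.~Szab\'o,
{\em Heegaard Floer homology and alternating knots},
Geom. Topol. {\bf 7} (2003), 225--254.

\bibitem[Rh]{Rh} S.~H.~Rhie,
{\em $n$-point gravitational lenses with $5(n-1)$ images},
arXiv:astro-ph/0305166.

\bibitem[SS]{SS} M.~Shub, D.~Sullivan,
{\em A remark on the Lefschetz fixed point formula for differentiable maps},
Topology {\bf 13} (1974), 189--191.

\end{thebibliography}

\end{document}
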